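\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,a4}

\newcommand{\area}{{\rm Area}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\LL}{\mathcal{L}}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title[The sharp Pleijel theorem]{The sharp constant in Pleijel's \\ nodal domain theorem for membranes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the $k$-th Dirichlet eigenfunction of an arbitrary bounded
planar domain has at most $(2/\pi+o(1))k$ nodal domains. The same holds for
Neumann eigenfunctions whenever Weyl's law is valid. The constant is optimal,
and the result settles a conjecture made by Polterovich in 2008. The proof
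replaces the Faber--Krahn inequality by a pointwise differential inequality
for solutions of the Helmholtz equation, which is an equality for the square
checkerboard.
\end{abstract}
\maketitle

\section{Introduction}
Consider the Laplacian on a bounded domain $\Omega\subset\mathbb{R}^2$, with
Dirichlet or Neumann boundary conditions. These are understood in the
variational sense, the form domain being $H^1_0(\Omega)$ or $H^1(\Omega)$.
Assuming that the spectrum is discrete, we denote the eigenvalues by
$\lambda_1\le\lambda_2\le\dots$ and choose any orthonormal basis of real
eigenfunctions, $-\Delta\phi_k=\lambda_k\phi_k$. Weyl's law
\begin{equation}\label{Weyl}
\lim_{k\to\infty}\frac{\lambda_k}{k}=\frac{4\pi}{\area(\Omega)}
\end{equation}
holds for the Dirichlet problem on every bounded open set. For the Neumann
problem it holds, for instance, on piecewise smooth domains with the cone
condition, on domains with the $H^1$ extension property (such as Lipschitz or
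uniform domains), and on H\"older domains of exponent greater than $1/2$;
see \cite{NS} and the references there.

Let $n_k$ be the number of nodal domains of $\phi_k$. Courant's theorem
\cite{CH} says that $n_k\le k$. For a fixed membrane, Pleijel \cite{Pl}
deduced from the Faber--Krahn inequality that
\begin{equation}\label{bound:pleijel}
\limsup_{k\to\infty}\frac{n_k}{k}\le\frac{4}{j_1^2}=0.691\ldots,
\end{equation}
$j_1$ being the first positive zero of $J_0$. Polterovich \cite{Po}, using a
result of Toth and Zelditch \cite{TZ}, proved \eqref{bound:pleijel} for
piecewise analytic free membranes. Prompted by \cite{BGS}, he also
conjectured that the optimal constant for regular planar domains, with either
boundary condition, is $2/\pi$ (see also \cite[Conjecture 3.10]{HH}).

The regularity needed for \eqref{bound:pleijel} in the Neumann case was later
lowered to $C^{1,1}$ by L\'ena \cite{Le}, and De Ponti, Farinelli and Violo
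\cite{DFV} treated uniform domains. The constant was reduced by a very small
amount by Bourgain \cite{Bo} and Steinerberger \cite{St}; Hassannezhad and
Sher \cite{HS} obtained such a reduction for the Neumann and Robin problems.
The best constant known to us is $4\pi/\Gamma\approx0.676$, where $\Gamma$ is
the first Dirichlet eigenvalue of the regular hexagon of unit area. It was
recently obtained in the Dirichlet case by Zhang \cite{Zh}, as a consequence
of the honeycomb theorem for spectral partitions. The hexagonal tiling shows
that one cannot go further using only that the nodal domains are disjoint and
have first eigenvalue $\lambda_k$.

In this paper we prove Polterovich's conjecture. For a fixed membrane no
regularity of the boundary is required.

\begin{theorem}\label{main}
Let $\Omega\subset\mathbb{R}^2$ be a bounded domain with Dirichlet or Neumann
boundary conditions. In the Neumann case, assume that the spectrum is discrete
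and satisfies \eqref{Weyl}. Then
$$
\limsup_{k\to\infty}\frac{n_k}{k}\le\frac{2}{\pi}=0.636\ldots
$$
\end{theorem}

As is well known, the constant cannot be lowered: on the square $(0,\pi)^2$
the eigenfunctions $\sin mx_1\sin mx_2$ and $\cos mx_1\cos mx_2$ have at least
$m^2$ nodal domains and index $k\sim\pi m^2/2$.

We count nodal domains by means of the map $\nabla\log|\phi_k|$, in the spirit
of the Alexandrov--Bakelman--Pucci method (cf.\ Cabr\'e \cite{Ca}). The main
point is that, at the wavelength scale, a suitably weighted Jacobian of this
map is at most $1$ plus a divergence. This inequality holds across the nodal
set, and so takes into account how neighbouring nodal domains fit together.
To discard the divergence we need a crude bound on the local growth of
$\phi_k$, which we prove without smoothness assumptions. In Section
\ref{sec:main} we state these two results and deduce the theorem. They are
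proved in Sections \ref{sec:local} and \ref{sec:growth}.

\section{Proof of Theorem \ref{main}}\label{sec:main}
Let $u\not\equiv0$ be a real solution of $\Delta u+u=0$ in a planar domain.
Writing $\avg$ for the mean value over a set, put
$$
E=u^2+|\nabla u|^2,\qquad v=\log E,\qquad
m(x,r)=\avg_{B(x,r)}(1+|\nabla v|).
$$
The zeros of $E$ are isolated, since the leading Taylor term of $u$ at such a
point is a harmonic polynomial. Let $a_j=(\partial_1-i\partial_2)^ju$, so that
$(\partial_1+i\partial_2)a_j=-a_{j-1}$ for $j\ge1$. Differentiation gives,
where $E\neq0$ and $u\ne0$ respectively,
\begin{gather}
\label{v}
|\nabla v|=\frac{|ua_1+\bar a_1a_2|}{E},\qquad
1+\Delta v=\frac{|ua_2-a_1^2|^2}{E^2},\\
\label{det}
4u^4\det\nabla^2\log|u|=E^2-|ua_2-a_1^2|^2.
\end{gather}
In particular, $v+|x|^2/4$ is subharmonic. We shall use two standard
consequences of the Riesz representation (see \cite[section 3.2]{Ho}).
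\begin{itemize}
\item[(S1)] If $\Delta V_j\ge-C$ in $B(0,2)$ and $\nabla V_j$ is bounded in
$L^1(B(0,2))$, then a subsequence of $\nabla V_j$ converges in $L^1(B(0,1))$.
\item[(S2)] If $V\le0$ is subharmonic in $B(0,2)$ and $|y|\le1$, then
$\int_{B(0,1)}|\nabla V|\le C|V(y)|$.
\end{itemize}
Fix once and for all $\chi\in C_c^\infty(B(0,1))$ with $\chi\ge0$ and
$\int\chi=1$.

\begin{proposition}\label{local}
There exist a constant $C$ and a continuous function $G\ge0$ on
$\mathbb{R}^2$, with $\int G=2\pi^2$, such that the following holds. Let
$u\not\equiv0$ be a real solution of $\Delta u+u=0$ in $B(x,r)$, $r\ge1$, and
let
$$
\rho=G(\nabla\log|u|)\,\bigl(\det\nabla^2\log|u|\bigr)_+,
$$
with $\rho=0$ on the nodal set. Then $\rho\le C$ and
\begin{equation}\label{bound:local}
\int\chi(y)\rho(x+ry)\,dy\le1+C\,\frac{m(x,r)}{r}.
\end{equation}
\end{proposition}

In the rest of this section $\Omega$ is as in Theorem \ref{main},
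$\lambda=\lambda_k\ge1$, and $u(x)=\phi_k(x/\sqrt\lambda)$ on
$\Omega_\lambda=\sqrt\lambda\,\Omega$. Constants do not depend on $k$.

\begin{proposition}\label{growth}
If $B(x,3)\subset\Omega_\lambda$, then $m(x,1)\le C\lambda^{32}$, where $C$
depends only on $\Omega$.
\end{proposition}

Fix $K>0$. Let $f=\rho$ where $|\nabla u|\le K|u|$, and $f=0$ elsewhere.
Where $f>0$ we have $|ua_2|\le2E$ by \eqref{det}, and so by \eqref{v}
\begin{equation}\label{flat}
|\nabla v|\le1+2K\quad\text{on }\{f>0\}.
\end{equation}
Proposition \ref{growth} is much too weak to be substituted into
\eqref{bound:local} directly, but together with \eqref{flat} it is sufficient.

\begin{lemma}\label{average}
Let $Q$ be a closed square whose concentric triple lies in $\Omega$, and let
$Q_\lambda=\sqrt\lambda\,Q$. Then
$\limsup_{k\to\infty}\avg_{Q_\lambda}f\le1$.
\end{lemma}

\begin{proof}
Suppose that $\avg_{Q_\lambda}f\ge1+2\varepsilon$ along a subsequence, with
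$\varepsilon>0$. Let $L$ be the side of $Q_\lambda$, and put
$J=\lfloor\frac14\log_2L\rfloor$, $s=\lfloor\sqrt J\rfloor$, $r_i=2^{-i}L$.
Let $f_i$ be obtained by averaging $f$ over the dyadic subsquares of
$Q_\lambda$ of side $r_i$, and let
$$
\ell_i(x)=\log\frac{4m(x,2r_i)}{m(x,r_i)}\ge0 .
$$
The sum of the $\ell_i$ over $J<i\le2J$ telescopes, and is at most $CJ$ on
$Q_\lambda$ by Proposition \ref{growth}. Since $f$ is bounded and the
differences $f_{i+1}-f_i$ are orthogonal, the sum of
$\avg_{Q_\lambda}|f_{i+s}-f_{i-s}|^2$ over the same range is at most $Cs$.
Hence for some $i$ in this range
$$
\avg_{Q_\lambda}\ell_i\le C,\qquad
\avg_{Q_\lambda}|f_{i+s}-f_{i-s}|^2\le C/s .
$$
Put $r=r_i\ge\sqrt L$. We have $f_{i-s}\ge1+\varepsilon$ on a proportion at
least $\varepsilon/C$ of $Q_\lambda$. For all $x$ outside a proportion
$O(2^{-s})$, the disk $B(x,r)$ lies in one dyadic square of side $r_{i-s}$.
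By Chebyshev's inequality, for large $k$ there is therefore a point
$x\in Q_\lambda$ such that $f_{i-s}$ is a constant $\ge1+\varepsilon$ on
$B(x,r)$, and
$$
m(x,2r)\le C_\varepsilon m(x,r),\qquad
\avg_{B(x,r)}|f_{i+s}-f_{i-s}|^2\le C_\varepsilon/s .
$$
Moreover, $f-f_{i+s}$ has mean zero on dyadic squares of side $2^{-s}r$. So,
along a subsequence, the functions $y\mapsto f(x+ry)$ converge weak-$*$ in
$L^\infty(B(0,1))$ to a constant $a\ge1+\varepsilon$.

As $f\le\rho$, \eqref{bound:local} now gives $m:=m(x,r)\ge\varepsilon r/C$ for
large $k$. In particular $m\to\infty$. The functions $V(y)=v(x+ry)/(rm)$
satisfy $\Delta V\ge-r/m\ge-C/\varepsilon$. Their gradients are bounded in
$L^1(B(0,2))$, and $\avg_{B(0,1)}|\nabla V|=1-1/m\to1$. By (S1) we may assume
that $\nabla V$ converges in $L^1(B(0,1))$, and then
$$
\avg_{B(0,1)}f(x+ry)|\nabla V(y)|\to a .
$$
But by \eqref{flat} the left-hand side is $O(1/m)$, a contradiction.
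\end{proof}

We turn to the nodal count. The following observation will be used here and
in Section \ref{sec:growth}. If $t\ge0$ and $U$ is a component of
$\{|u|>t\}$, then $(|u|-t)1_U$ belongs to the form domain. Indeed, it is
locally Lipschitz with gradient $\pm1_U\nabla u$, so it lies in $H^1$. In the
Dirichlet case it lies in $H_0^1$, being nonnegative and dominated by $|u|$.

For a nodal domain $D$ of $u$ and $|p|\le K$, set
$w_p=|u|e^{-p\cdot x}1_D$. Testing the equation with $ue^{-2p\cdot x}1_D$, we
get
\begin{equation}\label{energy}
\int|\nabla w_p|^2=(1+|p|^2)\int w_p^2 .
\end{equation}
Let $A>0$, $0<\eta<1/2$, $\delta>0$, and let $k$ be so large that
$\delta\sqrt\lambda>1$. Put
$d(x)=\lambda^{-1/2}\dist(x,\partial\Omega_\lambda)$ for
$x\in\Omega_\lambda$. Adapting the classification by $L^2$ mass used in
\cite{Le}, we call $D$ {\it peripheral} if
$$
\int_{\{d<2\delta\}}w_p^2\ge\eta\int w_p^2\quad\text{for some }|p|\le K .
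$$
We call $D$ {\it large} if $\area(D)>A$, and {\it ordinary} if it is neither
large nor peripheral. There are at most $\lambda\,\area(\Omega)/A$ large
domains.

For each peripheral domain, multiply the corresponding $w_p$ by a
$1$-Lipschitz cutoff equal to $1$ for $d\le2\delta$ and to $0$ for
$d\ge3\delta$. Scaling back to $\Omega$ and using \eqref{energy}, we obtain
functions with Rayleigh quotients at most $2(2+K^2)\lambda/\eta$. They are
nonzero on disjoint subsets of
$\Sigma_\delta=\{x\in\Omega:\dist(x,\partial\Omega)\le3\delta\}$. Use them in
the min-max principle, together with the Dirichlet eigenfunctions of
$\Omega\setminus\Sigma_\delta$ below the same level. By Weyl's law for
$\Omega$ and for $\Omega\setminus\Sigma_\delta$, the number of peripheral
domains is at most
\begin{equation}\label{bound:boundary}
\frac{2(2+K^2)\lambda}{\eta}
\left(\frac{\area(\Sigma_\delta)}{4\pi}+o(1)\right).
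\end{equation}

Now let $D$ be ordinary, let $|p|\le K$, and let $W$ be the maximum of $w_p$
on the compact set $\{d\ge\delta\}$. Then $0<\int w_p^2\le2AW^2$. The function
$|u(x)|1_D(x)\cosh x_3$ is subharmonic in $\Omega_\lambda\times\mathbb{R}$. So
if $d(x)=\delta$, the mean value inequality gives
$$
w_p(x)^2\le Ce^{2K}\int_{B(x,1)}w_p^2\le2Ce^{2K}\eta AW^2
$$
with an absolute constant $C$. Choose $\eta=\eta(A,K)$ so that
$2Ce^{2K}\eta A<1$. Then $W$ is attained at a point of $D\cap\{d>\delta\}$. At
this point $\nabla\log|u|=p$ and $\nabla^2\log|u|\le0$. Since $p$ was
arbitrary, the area formula for the map $\nabla\log|u|$ yields
\begin{equation}\label{bound:interior}
\int_{D\cap\{d>\delta\}}f\ \ge\ I_K:=\int_{|p|\le K}G(p)\,dp .
\end{equation}
On the other hand, covering $\{d\ge\delta\}$ by squares of a grid of mesh
$\delta\sqrt\lambda/10$, we see from Lemma \ref{average} that
$\int_{\{d>\delta\}}f\le\lambda(\area(\Omega)+o(1))$. Adding up the three
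classes, we find
$$
\limsup_{k\to\infty}\frac{n_k}{\lambda_k}\le\frac{\area(\Omega)}{A}
+\frac{(2+K^2)\area(\Sigma_\delta)}{2\pi\eta}+\frac{\area(\Omega)}{I_K}.
$$
Let $\delta\to0$, and then $A,K\to\infty$. The right-hand side tends to
$\area(\Omega)/(2\pi^2)$, and the theorem follows from \eqref{Weyl}. \qed

\section{Proof of Proposition \ref{local}}\label{sec:local}
\subsection{The weight}
Let $\Lambda=1-\pi/4$, so that $0<\Lambda<1/4$. Define the following functions
of a real variable $\sigma$:
\begin{gather*}
T=1+\sigma^2,\qquad R=2+\sigma^2,\qquad S=\sigma(3+2\sigma^2),\\
P=T\sqrt R,\qquad M=\arctan(\sigma/\sqrt R),\\
\mu=2PM-S+2\Lambda\sigma R,\qquad
\nu=\frac{2\sigma\mu+4\Lambda}{T}-2\mu',\\
\alpha=(\sigma\mu)',\qquad\beta=3\sigma\mu-R\mu',\qquad
\gamma=(\sigma M/\sqrt R)'.
\end{gather*}
Note that $\mu$ is odd and $\nu$ is even. We shall also meet the combinations
\begin{align*}
\kappa_0&=\tfrac14\bigl((9\sigma^2-8)\mu-\sigma(8+5\sigma^2)\mu'+R^2\mu''\bigr),\\
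\kappa_1&=\tfrac12\bigl(9\sigma\mu-(4+\sigma^2)\mu'-\sigma R\mu''\bigr),\\
\kappa_2&=\tfrac14\bigl(\mu+3\sigma\mu'+\sigma^2\mu''\bigr)=\tfrac14(\sigma\alpha)'.
\end{align*}

\begin{lemma}\label{weight}
The following statements hold.
\begin{itemize}
\item[(a)] $\kappa_0=R\gamma-4\Lambda\sigma$, $\kappa_1=\nu-4\Lambda$ and
$\kappa_2=\gamma-\sigma\nu$.
\item[(b)] The even functions $\sigma M/\sqrt R$, $\sigma\mu$,
$\sigma^3\alpha$, $\sigma^2(\beta+4\Lambda)$ and $\sigma^4\nu$ are smooth
functions of $\sigma^{-2}\in[0,\infty)$.
\item[(c)] $T|\mu|\le\Lambda\sqrt R$.
\item[(d)] $\nu\ge0$ and $\int_0^\infty\sigma\nu\,d\sigma=\pi/4$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $M'=1/P$ and $P'/P=\sigma(5+3\sigma^2)/(RT)$, whence
$P(S/P)'=2+2/(RT)$ and $P(\sigma R/P)'=2/T$. Therefore
\begin{equation}\label{ode1}
\Bigl(\frac{\mu}{P}\Bigr)'=\frac{4\Lambda R-2}{RTP},\quad\text{that is,}\quad
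RT\mu'=\sigma(5+3\sigma^2)\mu+4\Lambda R-2 .
\end{equation}
Differentiating once more,
\begin{equation}\label{ode2}
T(R\mu''+\sigma\mu')-(5+9\sigma^2)\mu=8\Lambda\sigma .
\end{equation}
Eliminating $\mu''$ from $\kappa_1$ gives $\kappa_1=\nu-4\Lambda$. Eliminating
$\mu''$ and then $\mu'$ from $\kappa_0$ gives
$$
RT(\kappa_0+4\Lambda\sigma)=\mu+\sigma(5+3\sigma^2)-2\Lambda\sigma R
=2PM+\sigma R=R^2T\gamma .
$$
Finally, $R\kappa_2+\sigma R\kappa_1-\kappa_0$ is $-T/2$ times the left-hand
side of \eqref{ode2}. It thus equals $-4\Lambda\sigma T$, and the formula for
$\kappa_2$ follows.

(b) Near $\sigma=\infty$ the function $\sigma M/\sqrt R$ is analytic in
$\sigma^{-2}$, so the other four are meromorphic in $\sigma^{-2}$. It suffices
to see that they are bounded. For $\sigma\to+\infty$ we have
$2M=\pi/2-\arcsin(1/T)$ and
$P=\sigma^3+2\sigma+1/(2\sigma)+O(\sigma^{-3})$. By the choice of $\Lambda$,
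this gives $\sigma\mu=-\Lambda+O(\sigma^{-2})$. The expansion can be
differentiated, so $\alpha=O(\sigma^{-3})$ and
$\beta=-4\Lambda+O(\sigma^{-2})$. By \eqref{ode1},
\begin{equation}\label{nu}
RT\nu=4-4\Lambda R-2S\mu,
\end{equation}
and the right-hand side is bounded.

(c) Let $\sigma\ge0$. The function $\mu/P$ vanishes at $0$ and at $\infty$,
and by \eqref{ode1} it first decreases and then increases. Hence $\mu\le0$.
Next, $1-\sigma\sqrt R/T\le1-\sigma^2R/T^2=T^{-2}$ and $R\le2T^2$, so
$$
RTP\Bigl(\frac\mu P+\frac{\Lambda}{T^2}\Bigr)'
=4\Lambda R\Bigl(1-\frac{\sigma\sqrt R}{T}\Bigr)-2\le8\Lambda-2<0 .
$$
Thus $\mu/P+\Lambda/T^2$ decreases to $0$, and $T\mu\ge-\Lambda\sqrt R$.

(d) For $\sigma>0$, \eqref{nu} and \eqref{ode1} give
$$
\Bigl(\frac{\sqrt R\,\nu}{2S}\Bigr)'
=\Bigl(\frac{2-2\Lambda R}{SP}-\frac\mu P\Bigr)'
=-\frac{2(3+12\sigma^2+8\sigma^4-6\Lambda T^2)}{S^2TP}<0 .
$$
So $\sqrt R\,\nu/S$ decreases to $0$, and $\nu>0$. By (a), $\sigma\nu$ is the
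derivative of $\sigma M/\sqrt R-\sigma\alpha/4$, which vanishes at $0$ and
tends to $\pi/4$.
\end{proof}

We define
$$
G(p)=4|p|^{-4}\nu(1/|p|).
$$
By the lemma, $G$ is nonnegative and extends continuously to $p=0$, and
$\int G=8\pi\int_0^\infty\sigma\nu\,d\sigma=2\pi^2$.

\subsection{The structure equations}
On the set where $\nabla u\ne0$, put
$$
\omega=\frac{\bar a_1}{|a_1|},\qquad\sigma=\frac{u}{|a_1|},\qquad
c=\frac{\omega^2a_2}{|a_1|},\qquad
\zeta=\frac{\omega^3a_3}{|a_1|}+2\sigma c-1 .
$$
From now on the functions defined above are evaluated at this $\sigma$. Let
$$
c_1=\re c,\qquad q=|c|^2+R,\qquad\tau=\frac{\sigma|c|^2-c_1}{q},\qquad
\theta=\sigma-2\tau ,
$$
and let $F=u^2+2|a_1|^2+|a_2|^2=|a_1|^2q$. Formula \eqref{det} reads
$4\sigma^4\det\nabla^2\log|u|=T^2-|\sigma c-1|^2=q\sigma\theta$. Therefore
\begin{equation}\label{rho}
\rho=\nu q(\sigma\theta)_+\le\nu T^2\le C .
\end{equation}
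With subscripts $c,\bar c$ denoting Wirtinger derivatives at fixed $\sigma$,
we have
\begin{equation}\label{tau}
q\tau_c=(\sigma-\tau)\bar c-\tfrac12,\qquad
\tau_{c\bar c}=\frac{R\theta}{q^2},\qquad
4q^2|\tau_c|^2=T^2-R\theta^2 .
\end{equation}

Let $X=\omega(\partial_1-i\partial_2)$ and
$\bar X=\bar\omega(\partial_1+i\partial_2)$. Then $Xa_1=ca_1$ and
$\bar Xa_1=-\sigma a_1$. Hence $X\log|a_1|=\frac12(c-\sigma)$,
$X\omega=-\frac12(c+\sigma)\omega$ and
$\bar X\omega=\frac12(\bar c+\sigma)\omega$. It follows that
\begin{equation}\label{structure}
\begin{aligned}
X\sigma&=\tfrac12(R-\sigma c),&
Xc&=\zeta+1-\tfrac52\sigma c-\tfrac32c^2,\\
\bar Xc&=-1+\tfrac32\sigma c+\tfrac12|c|^2,\quad&
\bar X\zeta&=(\bar c+2\sigma)\zeta-2q\tau .
\end{aligned}
\end{equation}
For a complex function $H$, set
$$
\LL H=\re\bigl[(\partial_1+i\partial_2)(\bar\omega H)\bigr]
=\re\bigl[\bar XH-\tfrac12(\bar c+\sigma)H\bigr].
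$$
This is the divergence of the vector field $(Y_1,Y_2)$ given by
$Y_1-iY_2=\bar\omega H$. In particular, $\LL X\Phi=\Delta\Phi$ for real
$\Phi$.

If $H$ is a smooth function of $\sigma$ and $c$, then by \eqref{structure}
$$
XH=H_c\zeta+X_0H,\qquad\LL H=\re(H_{\bar c}\bar\zeta)+\LL_0H,
$$
where the subscript $0$ means that $\zeta$ is replaced by $0$ after
differentiation. If $f_0,f_1$ are real functions of $\sigma$, then
\begin{multline}\label{affine}
\LL(f_0+f_1c)=-\tfrac12\sigma f_1'|c|^2
+\tfrac12\bigl((Rf_1)'-(\sigma f_0)'\bigr)c_1\\
+\tfrac12(Rf_0'-\sigma f_0)-f_1 .
\end{multline}
Further, \eqref{structure} gives $X_0|c|^2=\bar c-c-(c+\sigma)|c|^2$ and
$X_0(q\tau)=-\frac12(3c+\sigma)q\tau$, and so
\begin{equation}\label{X0}
\begin{gathered}
X_0\log q=-2\tau-c+\sigma,\qquad
X_0\tau=\tau\bigl(2\tau-\tfrac12c-\tfrac32\sigma\bigr),\\
\LL_0\tau=\tau(2\tau-c_1-2\sigma).
\end{gathered}
\end{equation}
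Finally, for every smooth real function $\Phi$ of $\sigma$ and $c$,
\begin{equation}\label{key}
\LL(\Phi_c\zeta-X_0\Phi)
=\Phi_{c\bar c}|\zeta|^2-2q\tau\re\Phi_c-\LL_0X_0\Phi .
\end{equation}
To verify this, we only have to see that the terms linear in $\zeta$ cancel.
By \eqref{structure},
$\partial_c\bar X_0=\bar X_0\partial_c+\frac12(\bar c+3\sigma)\partial_c$.
Hence the linear term of $\LL(\Phi_c\zeta)$ is
$$
\re\bigl[\zeta\bigl(\bar X_0\Phi_c+\tfrac12(\bar c+3\sigma)\Phi_c\bigr)\bigr]
=\re\bigl[\zeta(\bar X_0\Phi)_c\bigr]
=\re\bigl[\bar\zeta(X_0\Phi)_{\bar c}\bigr],
$$
which is the linear term of $\LL X_0\Phi$.

\subsection{The differential inequality}
Let $g=\alpha c+\beta$ and $H=\Lambda H_1+H_2+H_3$, where
\begin{gather*}
H_1=X\log F+4\tau,\qquad H_2=X(\mu\tau)+\tau g,\\
H_3=-\tfrac12\sigma\alpha(c+\sigma)-2M/\sqrt R .
\end{gather*}
We claim that
\begin{equation}\label{identity}
1+\LL H=\nu q(\tau^2+\sigma\theta)+\mathcal Q,
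\end{equation}
where
$$
\mathcal Q=(\Lambda+\mu\theta)\frac{R}{q^2}|\zeta|^2
+8\mu\tau\re(\tau_c\zeta)+4(\Lambda-\mu\theta)\tau^2 .
$$

By \eqref{X0}, $H_1=(\log q)_c\zeta-X_0\log q-(c-\sigma)$. So \eqref{key}
gives
\begin{equation}\label{H1}
\LL H_1=\frac R{q^2}|\zeta|^2-2\tau c_1+2\LL_0\tau
=\frac R{q^2}|\zeta|^2+4\tau^2-4\tau(c_1+\sigma).
\end{equation}

Next, $X_0(\mu\tau)=2\mu\tau^2-\frac12\tau g$, and thus
$H_2=\mu\tau_c\zeta-X_0(\mu\tau)+4\mu\tau^2$. By \eqref{key} and \eqref{tau},
\begin{multline*}
\LL H_2=\mu\theta\frac{R}{q^2}|\zeta|^2+8\mu\tau\re(\tau_c\zeta)
-\mu\tau\bigl(2(\sigma-\tau)c_1-1\bigr)\\
+\tfrac12\LL_0(\tau g)+2\LL_0(\mu\tau^2).
\end{multline*}
By \eqref{X0},
\begin{align*}
\LL_0(\tau g)&=\tau\LL g-\tfrac12\tau\re[g(\bar c+3\sigma)]+2\tau^2\re g,\\
\LL_0(\mu\tau^2)&=\tau^2\bigl(\mu(4\tau-c_1-2\sigma)-\tfrac12\re g\bigr).
\end{align*}
Therefore
\begin{equation}\label{H2}
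\LL H_2=\mu\theta\frac{R}{q^2}|\zeta|^2+8\mu\tau\re(\tau_c\zeta)
-4\mu\theta\tau^2-\tau\kappa,
\end{equation}
where, by \eqref{affine} and Lemma \ref{weight}(a),
\begin{align*}
\kappa&=\mu(2\sigma c_1-1)-\tfrac12\LL g+\tfrac14\re[g(\bar c+3\sigma)]\\
&=\kappa_2|c|^2+\kappa_1c_1+\kappa_0
=q(\gamma-\nu\tau)-4\Lambda(c_1+\sigma).
\end{align*}

For $H_3$ we use \eqref{affine} with $f_1=-\frac12\sigma\alpha$ and
$f_0=\sigma f_1-2M/\sqrt R$. Since $f_1'=-2\kappa_2$ and
$R\gamma=2M/\sqrt R+\sigma/T$, we get
\begin{equation}\label{H3}
\begin{aligned}
1+\LL H_3&=\sigma\kappa_2|c|^2+(\gamma-2\kappa_2)c_1+\sigma R(\gamma-\kappa_2)\\
&=q(\gamma\tau+\nu\sigma\theta).
\end{aligned}
\end{equation}
Adding $\Lambda$ times \eqref{H1} to \eqref{H2} and \eqref{H3} proves
\eqref{identity}.

The quadratic form $\mathcal Q$ in $(\zeta,\tau)$ is nonnegative. Indeed, the
last formula in \eqref{tau} and Lemma \ref{weight}(c) show that
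$$
R(\Lambda^2-\mu^2\theta^2)-4\mu^2q^2|\tau_c|^2=R\Lambda^2-T^2\mu^2\ge0 .
$$
This gives both $\Lambda\pm\mu\theta\ge0$ and the required bound on the mixed
term. Moreover, $\tau^2+\sigma\theta=(\sigma-\tau)^2$, and hence
$\tau^2+\sigma\theta\ge(\sigma\theta)_+$. In view of \eqref{rho} we have
proved that
\begin{equation}\label{pointwise}
\rho\le1+\LL H\quad\text{wherever }\nabla u\ne0 .
\end{equation}

\subsection{Integration}
Put $\xi=\sigma-\tau=(\sigma R+c_1)/q$. As
$X(\sigma\mu)=\frac12\alpha(R-\sigma c)$, we can write $H=X\Psi+Z$ with
$$
\Psi=\Lambda\log F-\mu\xi,\qquad
Z=\alpha+(\beta+4\Lambda)\tau-\alpha\xi c-2M/\sqrt R .
$$
Let $Y_1-iY_2=\bar\omega Z$. Then \eqref{pointwise} becomes
\begin{equation}\label{distribution}
\rho\le1+\Delta\Psi+\operatorname{div}Y .
\end{equation}
Since $|\tau|,|\xi|\le1+|\sigma|$ and $|\xi c|\le R$, Lemma \ref{weight}(b)
shows that $\mu\xi$ and $Y$ are bounded by an absolute constant.

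Let us check that \eqref{distribution} holds in the sense of distributions
across the critical set of $u$, which has measure zero. The functions
$$
\frac1{\sigma^2}=\frac{|a_1|^2}{u^2},\qquad
\frac\tau\sigma=\frac{u|a_2|^2-\re(a_2\bar a_1^2)}{uF},\qquad
\frac{\bar\omega}{\sigma}=\frac{a_1}{u},\qquad
\frac{\bar\omega c}{\sigma^2}=\frac{\bar a_1a_2}{u^2}
$$
are smooth wherever $u\ne0$. By Lemma \ref{weight}(b), so are $\Psi$ and $Y$.
Only the isolated zeros of $E$ remain. Near such a point, the equation
$\Delta w=1-\rho+\operatorname{div}Y$ has a continuous solution given by
Newtonian potentials, because $\rho$ and $Y$ are bounded. The function
$\Psi+w$ is subharmonic and bounded above in a punctured disk, hence
subharmonic in the whole disk. This proves \eqref{distribution} in $B(x,r)$.

Testing with $\chi_r=r^{-2}\chi((\,\cdot-x)/r)$, we obtain
$$
\int\chi_r\rho\le1+\frac Cr-\Lambda\int\nabla\chi_r\cdot\nabla v
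+\Lambda\int\Delta\chi_r\,\log\frac FE .
$$
The first integral on the right is $O(m(x,r)/r)$. By \eqref{v}, almost
everywhere $F/E=1+|\nabla v|^2+(1+\Delta v)$, so that
$$
0\le\log(F/E)\le2|\nabla v|+(1+\Delta v).
$$
The distribution $1+\Delta v$ is a positive measure. Integrating it against a
cutoff, we see that its mass on the support of $\chi_r$ is at most
$Cr^2m(x,r)$. As $|\Delta\chi_r|\le Cr^{-4}$, the last integral is
$O(m(x,r)/r^2)$, and \eqref{bound:local} follows. \qed

\section{Proof of Proposition \ref{growth}}\label{sec:growth}
For smooth domains much sharper growth bounds are known \cite{DF}. Here we use
the principle that, in two dimensions, fast growth forces many changes of sign
(cf.\ \cite{NPS}). To locate them we use the Wiman--Valiron method \cite{Ha}.

By a covering argument it suffices to bound $\int|\nabla v|$ over a disk of
radius $1/40$ whose centre is at distance at least $2$ from
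$\partial\Omega_\lambda$. Take the centre as the origin of a complex
coordinate $z$, and expand
$$
u(z)=\re\sum_{j\ge0}b_j\psi_j(|z|)z^j,\qquad\psi_j(r)=j!\,(2/r)^jJ_j(r),
$$
with $b_0$ real. On $[0,1]$ we have $1-\frac1{4(j+1)}\le\psi_j\le1$. The $b_j$
are bounded and not all zero, so $|b_j|e^{-j-\sqrt j}$ attains its maximum
$b>0$ at some $j=N$.

Since $|b_j|\le be^{2j}$, we have $|u|\le Cb$ for $|z|\le1/10$, and hence
$E\le Cb^2$ for $|z|\le1/20$. The $N$-th Fourier coefficient shows that
$|u|\ge\frac38\,40^{-N}b$ at some point with $|z|=1/40$. Applying (S2) to a
rescaling of $v+|z|^2/4-2\log b-C$, we get
$$
\int_{B(0,1/40)}|\nabla v|\le C(N+1).
$$
It remains to show that $N\le C\lambda^{32}$. We may assume that $N$ is large.
Below, $o(1)$ refers to $N\to\infty$ and is uniform in $u$.

Let $r=\exp\bigl(-1-\frac{1}{2\sqrt N}\bigr)$. By the choice of $N$, for
$r\le|z|\le re^{2/N}$,
$$
\frac{|b_jz^j|}{|b_N|r^N}
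\le\exp\Bigl(\frac{2j}N-\frac{(\sqrt j-\sqrt N)^2}{2\sqrt N}\Bigr)
\le\exp\Bigl(4-\frac{(\sqrt j-\sqrt N)^2}{4\sqrt N}\Bigr).
$$
The sum of the right-hand sides over $|j-N|>N^{7/8}$ is $o(1)$, and for the
remaining $j$ we have $\psi_j=1+O(1/N)$. Put
$$
\Pi(z)=\sum_{|j-N|\le N^{7/8}}b_jz^j,\qquad
t=\max_{|z|=r}|\Pi(z)|=|\Pi(z_0)|,\quad|z_0|=r .
$$
Then $t\ge|b_N|r^N$, and $u=\re\Pi+o(1)t$ in the annulus. In particular,
$|u|<2t$ on the circle $|z|=r$. By Bernstein's inequality for trigonometric
polynomials, the $n$-th derivative of $s\mapsto e^{-Ns}\Pi(z_0e^s)$ at $s=0$
has modulus at most $N^{7n/8}t$. Taylor's formula gives, with
$\varphi_0=\arg\Pi(z_0)$,
\begin{equation}\label{WV}
u\bigl(z_0e^{(a+i\varphi)/N}\bigr)
=t\bigl(e^a\cos(\varphi+\varphi_0)+o(1)\bigr)
\end{equation}
for $0\le a\le2$ and $|\varphi|\le N^{1/16}+1$.

Let $\varphi_1<\dots<\varphi_l$ be the points of $\pi\mathbb{Z}-\varphi_0$ in
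$[-N^{1/16},N^{1/16}]$, so that $l\ge N^{1/16}/2$. Let $I_j$ be the radial
segment $\varphi=\varphi_j$, $0\le a\le2$. By \eqref{WV}, $u$ does not vanish
on these segments and its signs on them alternate. Let $U_j$ be the component
of $\{x\in\Omega_\lambda:|u|>2t\}$ containing the outer end of $I_j$. It does
not meet the circle $|z|=r$, so it lies outside it.

We claim that at least $l/2$ of the sets $U_j$ are distinct. Partition
$\{1,\dots,l\}$ into blocks according to the path components of
$\bigcup_j(I_j\cup U_j)$. The sign of $u$ is constant on each component, so
consecutive indices lie in different blocks. The partition is also
non-crossing, because disjoint paths in $\{|z|\ge r\}$ cannot join two
interlacing pairs of points of the circle. Any such partition has at least
$l/2$ blocks. Indeed, a non-crossing partition has a block which is an
interval, and here it must be a singleton $\{j\}$. Delete $j$, delete also
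$j+1$ if it is in the same block as $j-1$, and use induction. The claim
follows.

The function $w=(|u|-2t)1_{U_j}$ belongs to the form domain. It vanishes for
$a=0$, and by \eqref{WV} it is at least $t$ on the arc $a=2$,
$|\varphi-\varphi_j|\le1$. The Cauchy--Schwarz inequality in the conformal
coordinates $(a,\varphi)$ gives $\|\nabla w\|\ge t$, where the norms are those
of $L^2(\Omega_\lambda)$. Testing the equation with $w$, we find
$$
\|\nabla w\|^2=\|w\|^2+2t\int w
\le\|w\|^2+2\sqrt{\lambda\,\area(\Omega)}\,\|\nabla w\|\,\|w\| ,
$$
whence $\|\nabla w\|^2\le C\lambda\|w\|^2$. Scaling back to $\Omega$, we have
at least $l/2$ functions which are nonzero on disjoint sets and have Rayleigh
quotients at most $C\lambda^2$. By the min-max principle and \eqref{Weyl},
$l\le C\lambda^2$. Therefore $N\le C\lambda^{32}$. \qed

\begin{remark}
For $u=\cos x_1+\cos x_2$ one has $\tau=\zeta=0$, so that \eqref{pointwise} is
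an equality. The nodal domains of this function are squares of area $2\pi^2$,
and $\nabla\log|u|$ maps each of them diffeomorphically onto $\mathbb{R}^2$.
This is why nothing is lost in the proof.
\end{remark}

\begin{remark}
The boundary conditions were used only through \eqref{Weyl} and through the
fact that the functions $(|u|-t)1_U$, multiplied by Lipschitz functions, lie
in the form domain. Hence Theorem \ref{main} also holds for mixed
Dirichlet--Neumann conditions on a Lipschitz domain. We do not treat free
membranes so irregular that Weyl's law fails. The argument is two-dimensional,
and it leaves open the optimal constant in higher dimensions.
\end{remark}

\end{document}
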